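# The operator space UMD property depends on the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pisier asked whether the operator space UMD property $\mathrm{OUMD}_p$ is independent of $p$. We show that it is not. For any $1<p_0<p_1<\infty$ there is an operator space structure on $\ell_2$ that is $\mathrm{OUMD}_p$ exactly when $p_0<p<p_1$. Conversely, the admissible exponents of any operator space form an open interval.

## 1. Introduction

The geometry of an operator space $E$ is studied through Pisier's vector-valued Schatten classes $S_p[E]$ [Pi]. A basic question about any property defined in this way is whether $p$ matters. Parcet [Pa] introduced B-convexity and K-convexity of operator spaces and proved that neither depends on $p\in(1,\infty)$. Junge and Parcet [JP] then proved that all versions of these two notions coincide.

The same question for unconditionality of martingale differences goes back to [Pi, Chapter 4]. One says that $E$ is $\mathrm{OUMD}_p$ if martingale transforms by signs are uniformly bounded on $L_p(M;E)$, for all filtrations of all hyperfinite von Neumann algebras $M$ with a faithful normal tracial state. Put
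$$I(E)=\{p\in(1,\infty): E\text{ is }\mathrm{OUMD}_p\}.$$
For Banach spaces, UMD does not depend on $p$. For operator spaces the following was known.

* Pisier and Xu [PX] proved that $S_p$ is $\mathrm{OUMD}_p$.
* Musat [M] proved that the row and column subspaces of $S_s$, $1<s<\infty$, are $\mathrm{OUMD}_p$ for all $p$. She also showed that $S_s$ is $\mathrm{OUMD}_p$ when $|1/p-1/s|<\min(1/s,1/s')$. The proof in [M] for all pairs $(p,s)$ has a gap, found by Parcet. We use only the unaffected part, which is reproved in [Q1, Appendix].
* Qiu [Q1] characterized $\mathrm{OUMD}_p$ by triangular truncation. He calls the dependence on $p$ "one of the main open problems in this direction".

To my knowledge the problem has remained open. The recent theorem of Huang and Sukochev [HS] concerns a different question, the Banach space UMD property of symmetric spaces of operators.

**Theorem.**

1. *For all $1<p_0<p_1<\infty$ there is an operator space $E$, isometric to $\ell_2$ as a Banach space, with $I(E)=(p_0,p_1)$.*
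2. *For every operator space $E$, the set $I(E)$ is an open interval, possibly empty.*

Thus $\mathrm{OUMD}_p$ does not imply $\mathrm{OUMD}_q$ for any $p\ne q$. For the space in part 1, $S_p[E]$ is B-convex for every $p\in(1,\infty)$, by [Pa]. But it is UMD, and the Hilbert transform is completely bounded on $L_p(\mathbb T;E)$, only for $p_0<p<p_1$. We do not decide whether intervals $(1,p_1)$ or $(p_0,\infty)$ occur, nor Ruan's question whether the column space $C$ is $\mathrm{OUMD}_p$.

**Method.** Put random signs on a binary tree. Roughly, a vector has order $j$ if it lives on boundedly many branches, on the event that $j$ signs further along the branch equal $+1$. We prove that triangular truncation sends a vector of order $j$ to within relative distance $C2^{-(j-i)/2}$ of the vectors of order $i$. So we can shrink the norm of vectors of order $j$ by almost $2^{-j/2}$ and keep $\mathrm{OUMD}_p$. At a smaller exponent, this much shrinking violates Stein's inequality.

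Testing UMD on conditional expectations in this way follows Bourgain [B] and Qiu [Q2]. Summing K-functionals follows [DFJP].

## 2. Preliminaries

We write $\|\cdot\|_r$ for Schatten and noncommutative $L_r$ norms. Complex powers of a positive matrix are taken on its support. For $y\in M_m\otimes E$ let
$$\|y\|_{r,s;E}=\inf\{\|c\|_{2r}\|u\|_{M_m(E)}\|d\|_{2s}:\ y=cud\}.$$
This is the norm of $C_r\otimes_hE\otimes_hR_s$, where $C_s$ and $R_s$ are the column and row subspaces of $S_s$. We use these standard facts.

* $\|\cdot\|_{p,p;E}$ is the norm of $S_p^m[E]$. The functor $S_p[\cdot]$ respects subspaces, quotients and $\ell_p$-sums. It respects complex interpolation in $p$ and $E$ jointly. Also $S_p^m[E]^*=S_{p'}^m[E^*]$ and $S_p[L_p]=L_p(S_p)$. See [Pi, Chapters 1–2].
* The cb norm of a map can be computed with any one of the norms $\|\cdot\|_{r,s}$ [JP, Lemma 1.2].
* $R_s=C_{s'}$, $R_2=OH$ and $R_s\otimes_hR_s=R_s$. Isometrically [Q1, §3],
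$$R_s\otimes_hR_q=S_r,\qquad \frac1r=\frac12+\frac12\Big(\frac1q-\frac1s\Big).\tag{1}$$
* $R_s$ is $\mathrm{OUMD}_p$ for all $1<s,p<\infty$ ([M]; [Q1, Appendix]).

Let $T$ be the map on matrices that changes the sign of the entries strictly below the diagonal. It is a self-adjoint unitary on $S_2^m$.

**Proposition 2.1.** *For $1<p<\infty$ the following are equivalent: (a) $E$ is $\mathrm{OUMD}_p$; (b) $S_p[E]$ is UMD; (c) $T$ is bounded on $S_p^m[E]$, uniformly in $m$.*

*Proof.* For (b)$\Leftrightarrow$(c) see [Q1, §4] and [NR]. The equivalence (a)$\Leftrightarrow$(b) is an unpublished result of Musat, quoted in [Q1], so we include a proof. Classical filtrations tensored with $M_m$ give (a)$\Rightarrow$(b).

Assume (b), and let $x_0,\dots,x_N\in M\otimes E$ be a martingale. We may replace the $k$-th algebra of the filtration by the one generated by the coefficients of $x_0,\dots,x_k$. Then $M$ embeds in the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$, with no change of norms. The space $L_p(\mathcal R;E)$ is UMD, being the closure of an increasing union of copies of $S_p^{2^n}[E]$.

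Below, $\approx$ denotes an arbitrarily small error in this space. Choose a unital finite-dimensional subalgebra $\mathcal A_k$ of the $k$-th algebra that nearly contains the coefficients of $x_0,\dots,x_k$. Since $(\mathcal A_k'\cap\mathcal R)'\cap\mathcal R=\mathcal A_k$, there is a finitely valued random unitary $u_k\in\mathcal A_k'\cap\mathcal R$ with
$$\mathbb E\,u_kx_{k+1}u_k^*\approx \mathcal E_{\mathcal A_k}x_{k+1}=\mathcal E_{\mathcal A_k}x_k\approx x_k .$$
Take the $u_k$ independent and put $g=u_0\cdots u_{N-1}$. As $u_l$ nearly commutes with $x_k$ for $l\ge k$,
$$\mathbb E(gx_Ng^*\mid u_0,\dots,u_{k-1})\approx gx_kg^*.$$
The UMD inequality for this classical martingale gives (a). ∎

Let $e_k$ be the projection onto the first $k$ coordinates. Call a positive invertible matrix $V$ *$K$-regular* if $e_kVe_k\le KV$ for all $k$.

**Lemma 2.2.** *The following hold, with constants independent of the dimensions.*

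(a) $T(y)T(y')^*=yy'^*-T\big(T(y)y'^*-yT(y')^*\big)$.

(b) *For a finite family $c=(c_u)$ of matrices,*
$$\|Tc\|_{S_2[\ell_\infty]}\le C\|c\|_{S_2[\ell_2]}^{3/4}\|c\|_{S_2[\ell_\infty]}^{1/4}.$$

(c) *If $1<t<\infty$, $G\ge0$ and $\|G\|_t\le2$, there is a $K_t$-regular $V\ge G$ with $\|V\|_t\le5$.*

(d) *If $V$ is $K$-regular, then $T_\gamma y=V^{-\gamma}T(V^\gamma y)$ is bounded on $S_r^m$ whenever $|\operatorname{Re}\gamma|+|1/r-1/2|<1/2$. For fixed $K$, the bound is locally uniform in $(\operatorname{Re}\gamma,1/r)$.*

*Proof.* (a) This is Cotlar's identity. Split $y=y_1+y_2$ and $y'=y_1'+y_2'$ into upper and strictly lower parts. Then
$$yy'^*-T(y)T(y')^*=2(y_1y_2'^*+y_2y_1'^*),$$
$$T(y)y'^*-yT(y')^*=2(y_1y_2'^*-y_2y_1'^*).$$
Here $y_1y_2'^*$ is strictly upper triangular and $y_2y_1'^*$ is strictly lower triangular.

(b) $T$ is bounded on $S_2[\ell_{8/3}]=(S_4[\ell_4],S_{4/3}[OH])_{1/2}$. This space also equals $(S_2[\ell_2],S_2[\ell_\infty])_{1/4}$, and it is contractively contained in $S_2[\ell_\infty]$.

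(c) We use Rubio de Francia's iteration. Let $G_0$ be $G$ plus a small positive multiple of the identity. Junge's Doob inequality [J], for the filtration $M_k\oplus\ell_\infty^{m-k}$, gives successively $G_{n+1}$ with $e_kG_ne_k\le G_{n+1}$ for all $k$ and $\|G_{n+1}\|_t\le c_t\|G_n\|_t$. Take $V=\sum_n(2c_t)^{-n}G_n$.

(d) $T$ acts on the $k$-th column as $2e_k-1$, and $\|V^{\pm1/2}e_kV^{\mp1/2}\|\le\sqrt K$. So $T_\gamma$ is bounded on $S_2$ when $\operatorname{Re}\gamma=\pm1/2$. It is bounded on every $S_r$, $1<r<\infty$, when $\operatorname{Re}\gamma=0$. Apply Stein interpolation. ∎

**Lemma 2.3.** *Let $\alpha=\sum_wa_w$ be a finite sum of positive matrices, and let $s$ be purely imaginary. Then*
$$\Big\|\alpha^{1+s}-\sum_wa_w^{1+s}\Big\|_2^2\le(2+|s|)^2\Big(\|\alpha\|_2^2-\sum_w\|a_w\|_2^2\Big).$$

*Proof.* Take spectral decompositions $\alpha=\sum\lambda P_\lambda$ and $a_w=\sum\mu P_{w,\mu}$ over the positive eigenvalues. Give $(\lambda,w,\mu)$ the mass $\mu^2\operatorname{tr}(P_\lambda P_{w,\mu})\ge0$, and put $\varrho=\lambda/\mu$. Then
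$$\int1=\sum\|a_w\|_2^2,\qquad \int\varrho=\|\alpha\|_2^2,\qquad \int\varrho^{-1}=\sum\operatorname{tr}(\alpha^{-1}a_w^3)\le\int1,$$
the last because $a_w^{1/2}\alpha^{-1}a_w^{1/2}\le1$. Hence $\int(\varrho-1)^2/\varrho\le\|\alpha\|_2^2-\sum\|a_w\|_2^2$.

Expanding in spectral projections also gives $\|\sum a_w^{1+s}\|_2\le\|\alpha\|_2$. So the left side of the lemma is at most
$$2\int\varrho\,(1-\operatorname{Re}\varrho^s)=\int\varrho\,|\varrho^s-1|^2.$$
Finally, $\varrho|\varrho^s-1|\le|\varrho^{1+s}-1|+|\varrho-1|\le(2+|s|)|\varrho-1|$. ∎

## 3. The tree

Fix integers $D\ge1$ and $\Lambda\ge2$. Consider the binary tree of height $n_{D+1}=\sum_{j=0}^D\Lambda^{j+1}$. The level of a node $u$ is $|u|$, and $u|k$ is its ancestor at level $k$. The letters $x,x'$ denote leaves.

Choose random levels $\mathbf n=(n_0<\dots<n_D)$ so that the gaps $n_{j+1}-n_j$, $0\le j\le D$, are independent and uniform on $\{1,\dots,\Lambda^{j+1}\}$. Let $\mathcal G_j=\sigma(n_{j+1},\dots,n_D)$. Given $\mathcal G_j$, the level $n_j$ is uniform on $\Lambda^{j+1}$ values, while $n_j-n_0\le2\Lambda^j$. So for every $k$,
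$$\mathbb P(n_0\le k<n_j\mid\mathcal G_j)\le2/\Lambda.\tag{2}$$

Independently, put independent uniform signs $\xi(u)$ on the nodes. Let $\nu$ be the number of pairs $(\mathbf n,\xi)$. Let
$$\Omega=\{(\mathbf n,v,\xi):|v|=n_0\},$$
with the measure $\mu$ giving mass $1/\nu$ to each point. For $0\le j\le D$ put
$$\Omega_j(x)=\{(\mathbf n,v,\xi):\ v=x|n_0,\ \ \xi(x|n_1)=\dots=\xi(x|n_j)=1\}.$$
Then $\mu(\Omega_j(x))=2^{-j}$. For given $\mathbf n$, the indicator $1_{\Omega_j(w)}$ makes sense for every node $w$ with $|w|\ge n_j$.

For $y,h:\Omega\to M_m$ write $\tau(y)=\int\operatorname{tr}y\,d\mu$ and $\langle y,h\rangle=\tau(y^*h)$. Define
$$I_j(y)=\mathbb E\Big(\sum_{|v|=n_0}y(\mathbf n,v,\xi)\ \Big|\ \mathcal G_j\Big),$$
so that $\int y\,d\mu=\mathbb E I_j(y)$. The map $T$ acts pointwise on such functions.

A *$j$-family* is a family $a=(a_x)$ of positive $\mathcal G_j$-measurable matrices indexed by the leaves. For a node $u$, let $a_u$ be the sum of $a_x$ over the leaves descending from $u$. Thus $a_\emptyset=\sum_xa_x$. Put
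$$|a|_t=(\mathbb E\|a_\emptyset\|_t^t)^{1/t},\qquad \Gamma_la=\sum_xa_x1_{\Omega_l(x)}\quad(l\le j).$$
If $i\le j$, a $j$-family is also an $i$-family, and $\Gamma_ja\le\Gamma_ia$.

For matrices $0\le\alpha\le A$ and $t\ge1$, the Araki–Lieb–Thirring inequality gives $\operatorname{tr}\alpha^t\le\operatorname{tr}(\alpha A^{t-1})$. Taking $A=a_\emptyset$, we get, for $B\subset\Omega$,
$$\|1_B\Gamma_la\|_t^t\le|a|_t^t\,\max_x\|I_j(1_{B\cap\Omega_l(x)})\|_\infty .\tag{3}$$
In particular $\|\Gamma_la\|_t\le|a|_t$, which also holds for $t=\infty$.

For $1<t<\infty$ define
$$[z]_{j,t}=\inf\{|a|_t^{1/2}\|k\|_{2t'}:\ z=(\Gamma_ja)^{1/2}k,\ a\text{ a $j$-family}\}.$$
By Hölder's inequality, $\|z\|_2\le[z]_{j,t}$. A factorization $z=(\Gamma_ja)^{1/2}k$ with $k^*k\le\beta$ exists if and only if
$$\begin{pmatrix}\Gamma_ja&z\\ z^*&\beta\end{pmatrix}\ge0\quad\text{on }\Omega.\tag{4}$$

## 4. The decay estimate

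In this section $D$ is fixed. We take a sequence of parameters $\Lambda\to\infty$, an arbitrary sequence of matrix sizes $m$, and a free ultrafilter. The sequence index is suppressed, and limits and $o(1)$ refer to the ultrafilter. Let $\mathbf H$ be the Hilbert space ultraproduct of the spaces $L_2(\Omega;S_2^m)$.

By (4), the sequences with bounded $[z]_{j,t}$ form a linear subspace of $\mathbf H$. Let $\mathcal S_j$ be its closure. For a positive function $\rho:\Omega\to M_m$ put
$$\Theta_l(\rho)=\sup\{\tau(\rho\,\Gamma_la):\ a\text{ an $l$-family},\ |a|_2\le1\}\le\|\rho\|_2 .$$
This quantity is unchanged when $\rho$ is conjugated by a constant unitary.

**Lemma 4.1.** *The space $\mathcal S_j$ does not depend on $t\in(1,\infty)$. If $h\perp\mathcal S_i$ and $l\ge i$, then $\Theta_l(|h^*|)\to0$.*

*Proof.* For $0\le\sigma\le1$ put
$$\lambda_\sigma(h)=\sup\{\|(\Gamma_ja)^{1/2}h\|_{2/(1+\sigma)}:\ a\text{ a $j$-family},\ |a|_{1/\sigma}\le1\}\le\|h\|_2 .$$
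By duality, $h$ is orthogonal to the space defined with exponent $t$ exactly when $\lambda_{1/t}(h)\to0$. So it suffices to show that $\lambda_\sigma(h)$ is log-convex in $\sigma$.

Given $|a|_t\le1$, write $a_x=a_\emptyset^{1/2}\pi_xa_\emptyset^{1/2}$, where $\pi$ is a $j$-family with $\sum\pi_x\le1$. Put $A=a_\emptyset^t$ and
$$f(\zeta)=(\Gamma_j\pi)^{1/2}A^{\zeta/2}h .$$
Then $|f(\zeta)|^2=h^*(\Gamma_ja^\zeta)h$, where $a_x^\zeta=A^{\bar\zeta/2}\pi_xA^{\zeta/2}$. For $\operatorname{Re}\zeta=\sigma$ we have $|a^\zeta|_{1/\sigma}\le1$, so $\|f(\zeta)\|_{2/(1+\sigma)}\le\lambda_\sigma(h)$. At $\zeta=1/t$ the family $a^\zeta$ is $a$. The three lines theorem gives log-convexity.

For the second assertion, use $\Theta_l\le\Theta_i$ and $\tau(|h^*|\alpha)\le\|\alpha^{1/2}\|_4\|\alpha^{1/2}h\|_{4/3}$. ∎

**Proposition 4.2.** *Fix $K$ and a real $\gamma$ with $|\gamma|<1/2$. Let $T_\gamma$ be defined by a sequence of $K$-regular matrices $V$. If $i\le j$, $z\in\mathcal S_j$ and $h\perp\mathcal S_i$, then*
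$$\lim|\langle z,T_\gamma h\rangle|\le C_{K,\gamma}\,2^{-(j-i)/2}\|z\|_{\mathbf H}\|h\|_{\mathbf H}.$$

*Proof.* By density and scaling, assume that $\|h\|_2=1$ and $z=\alpha_j^{1/2}k$. Here $\alpha_l=\Gamma_la$ for a $j$-family $a$ with $|a|_2\le1$, and $\|k\|_4\le1$.

Write $h=|h^*|v_h$ in polar form, and put
$$h_\zeta=|h^*|^{1-\zeta}v_h,\qquad g_\zeta=T_{\gamma(1-2\zeta)}h_\zeta .$$
By Lemma 2.2(d), there are $\sigma_0\in(0,1/2)$ and $C$, depending only on $K$ and $\gamma$, such that
$$\|g_\zeta\|_{2/(1-\sigma)}\le C\qquad\text{for }-\sigma_0\le\sigma=\operatorname{Re}\zeta\le1/2 .$$
Consider the entire function
$$\Phi(\zeta)=\tau\big((\alpha_j^{2\zeta}-2^{i-j}\alpha_i^{2\zeta})\,g_\zeta\, g_{\bar\zeta}^*\big).$$
It is bounded by $2C^2$ on $0\le\operatorname{Re}\zeta\le1/2$. Steps 1 and 2 show that, uniformly in purely imaginary $s$,
$$|\Phi((1+s)/2)|\le(1+|s|)\,o(1).\tag{5}$$

*Step 1: linearization.* The function $\phi(n)=\sum_{|u|=n}\|a_u\|_2^2$ is $\mathcal G_j$-measurable and nonincreasing, with $\phi(0)=\|a_\emptyset\|_2^2$. By (2), $\mathbb E(\phi(n_0)-\phi(n_j))\le2/\Lambda$. Put
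$$\beta_l=\sum_{|w|=n_j}a_w^{1+s}1_{\Omega_l(w)}\qquad(l\le j).$$
Apply Lemma 2.3 at a point $(\mathbf n,v,\xi)$. The bracket on its right side is at most $\sum\operatorname{tr}(a_wa_{w'})$, summed over distinct descendants $w,w'$ of $v$ at level $n_j$. The sum of these quantities over $v$ is $\phi(n_0)-\phi(n_j)$. Hence
$$\|\alpha_l^{1+s}-\beta_l\|_2\le(2+|s|)(2/\Lambda)^{1/2}.$$
Moreover,
$$\beta_j-2^{i-j}\beta_i=\sum_{l=i}^{j-1}2^{l+1-j}\big(\beta_{l+1}-\tfrac12\beta_l\big).$$
So it suffices to prove that, for $i\le l<j$ and $\zeta=(1+s)/2$, uniformly in $s$,
$$\tau\big((\beta_{l+1}-\tfrac12\beta_l)\,g_\zeta g_{\bar\zeta}^*\big)=o(1).\tag{6}$$

*Step 2: cancellation.* For $|u|=n_{l+1}$ let $\chi_u=1_{\Omega_l(u)}\xi(u)$. Let $f_u$ be the sum of $a_w^{1+s}$ over the descendants $w$ of $u$ at level $n_j$. The family $(f_u)$ is $\mathcal G_l$-measurable, and
$$\beta_{l+1}-\tfrac12\beta_l=\tfrac12\sum_uf_u\chi_u .$$
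For $Y:\Omega\to M_m$ put
$$\mathbf c(Y)=(I_l(\chi_uY))_u,\qquad \|Y\|_{(r)}=\big(\mathbb E\|\mathbf c(Y)\|_{S_2[\ell_r]}^2\big)^{1/2}.$$
We need three estimates.

First, for matrices $c,d$ and contractions $b_u$, Cauchy–Schwarz gives
$$\Big|\sum_u\operatorname{tr}(f_u\,cb_ud)\Big|\le\sum_w\|a_w^{1/2}c\|_2\|da_w^{1/2}\|_2\le\|a_\emptyset\|_2\|c\|_4\|d\|_4 .$$
Therefore
$$|\tau((\beta_{l+1}-\tfrac12\beta_l)Y)|\le\|Y\|_{(\infty)}.\tag{7}$$

Second, given $\mathcal G_l$, the signs $\xi(u)$ at level $n_{l+1}$ are independent of each other and of the sets $\Omega_l(\cdot)$. So the $\chi_u$ are orthogonal for $I_l$, with norms at most $1$. Bessel's inequality gives $\|Y\|_{(2)}\le\|Y\|_2$. As $\mathbf c$ commutes with $T$, Lemma 2.2(b) gives
$$\|TY\|_{(\infty)}\le C\|Y\|_2^{3/4}\|Y\|_{(\infty)}^{1/4}.\tag{8}$$

Third,
$$\|y_1y_2^*\|_{(\infty)}^2\le\Theta_l(y_1y_1^*)\,\Theta_l(y_2y_2^*).\tag{9}$$
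To see this, recall that for positive matrices $\rho_x$, Lagrange duality gives
$$\min\{\|\rho\|_2:\rho\ge\rho_x\ \forall x\}=\max\Big\{\sum_x\operatorname{tr}(b_x\rho_x):\ b_x\ge0,\ \Big\|\sum_xb_x\Big\|_2\le1\Big\}.$$
Apply this on each atom of $\mathcal G_l$. For $n=1,2$ we obtain a $\mathcal G_l$-measurable $\rho_n$ with
$$I_l(1_{\Omega_l(x)}y_ny_n^*)\le\rho_n\ \text{ for all }x,\qquad \mathbb E\|\rho_n\|_2^2=\Theta_l(y_ny_n^*)^2 .$$
By operator Cauchy–Schwarz, $I_l(\chi_uy_1y_2^*)=\rho_1^{1/2}b_u\rho_2^{1/2}$ with contractions $b_u$. This proves (9).

Now let $\zeta=(1+s)/2$. The matrix $U=V^{-\gamma s}$ is a constant unitary, and
$$g_\zeta g_{\bar\zeta}^*=U^*\,T(y)T(y')^*\,U^*,\qquad y=Uh_\zeta,\quad y'=U^*h_{\bar\zeta}.$$
Both $yy^*$ and $y'y'^*$ are conjugates of $|h^*|$ by constant unitaries. So $\Theta_l(yy^*)$ and $\Theta_l(y'y'^*)$ equal $\Theta_l(|h^*|)$, which is $o(1)$ by Lemma 4.1.

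The functions $y,y',Ty,Ty'$ are bounded in $L_4$. By (9), each of $yy'^*$, $T(y)y'^*$ and $yT(y')^*$ is $o(1)$ in $\|\cdot\|_{(\infty)}$, and each is bounded in $L_2$. Cotlar's identity and (8) give $\|T(y)T(y')^*\|_{(\infty)}=o(1)$. Multiplication by constant unitaries preserves this seminorm. So (7) gives (6), and (5) follows.

*Step 3: return to $L_2$.* Apply the three lines theorem to $\Phi(\zeta)/(1+\zeta)$. By (5), $\Phi(\theta)\to0$ for every fixed $\theta\in(0,\sigma_0)$. Hence
$$\lim\tau(\alpha_j^{2\theta}g_\theta g_\theta^*)=2^{i-j}\lim\tau(\alpha_i^{2\theta}g_\theta g_\theta^*)\le C^2\,2^{i-j}.$$
The function $\Xi(\zeta)=\tau(k^*\alpha_j^{1/2+\zeta}g_\zeta)$ is bounded by $C$ on $|\zeta|\le\sigma_0$, by Hölder's inequality. So $|\Xi(\theta)-\Xi(0)|\le2C\theta/\sigma_0$. We have $\Xi(0)=\langle z,T_\gamma h\rangle$ and
$$|\Xi(\theta)|=|\tau(z^*\alpha_j^\theta g_\theta)|\le\|z\|_2\,\tau(\alpha_j^{2\theta}g_\theta g_\theta^*)^{1/2}.$$
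Take the limit along the ultrafilter, and then let $\theta\to0$. ∎

## 5. Operator spaces that are good at the exponent $p$

Fix $1<p<\infty$, and give $L_2(\Omega)$ the operator space structure $R_p$. Write $X_p=S_p^m[R_p]$. Then
$$\|y\|_{X_p}=\Big\|\Big(\int yy^*d\mu\Big)^{1/2}\Big\|_p,\qquad \|y\|_{p',p;R_p}=\|y\|_2 .$$
The dual norm of $X_p$ for $\langle\cdot,\cdot\rangle$ is that of $X_{p'}$.

For $1\le j\le D$, let $Z_j$ be the space of functions supported in $\bigcup_x\Omega_j(x)$. Define
$$\|z\|_{M_m(Z_j)}=\inf\max\{\|a_\emptyset\|_{M_m(L_{p'}(\mathbb P))},\ \|\beta\|_{M_m(L_p(\Omega))}\},$$
where the infimum is over $j$-families $a$ and functions $\beta$ satisfying (4). Condition (4) is stable under sums, direct sums and conjugation by constant block diagonal matrices. So these are norms satisfying Ruan's axioms. The inclusion $Z_{j+1}\subset Z_j$ is completely contractive.

**Lemma 5.1.** $[z]_{j,p'}\le\|z\|_{p',p;Z_j}\le2[z]_{j,p'}$.

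*Proof.* If $z=cud$ and $(a,\beta)$ satisfies (4) for $u$, then $(cac^*,d^*\beta d)$ satisfies (4) for $z$. Since $S_t[L_t]=L_t(S_t)$, this gives the first inequality.

Conversely, suppose (4) holds with $|a|_{p'}<1$ and $\|\beta\|_p<1$. Factor $\beta=d_1bd_2$ with $\|d_1\|_{2p},\|d_2\|_{2p}<1$ and $\|b\|_{M_m(L_p)}\le1$. For small $\eta>0$ put $d=(d_1d_1^*+d_2^*d_2+\eta)^{1/2}$. Then $\|d\|_{2p}\le\sqrt2$ and $\|d^{-1}\beta d^{-1}\|_{M_m(L_p)}\le1$.

The same argument gives a positive invertible $c$ with $\|c\|_{2p'}\le\sqrt2$ and $\|c^{-1}a_\emptyset c^{-1}\|_{M_m(L_{p'})}\le1$. Then $\|c^{-1}zd^{-1}\|_{M_m(Z_j)}\le1$. ∎

In particular, the inclusion $Z_j\to R_p$ is completely contractive. For $\varepsilon>0$ define
$$Q_{j,\varepsilon}(y)=\inf_z\big(\|y-z\|_{X_p}^p+\varepsilon^p\|z\|_{S_p[Z_j]}^p\big)^{1/p}\quad(1\le j\le D),$$
and put $Q_{D+1,\varepsilon}(y)=\|y\|_{X_p}$. These norms increase with $j$ and with $\varepsilon$. Each is the $S_p$-norm of an operator space structure on $L_2(\Omega)$; for $j\le D$ that structure is a quotient of $R_p\oplus_pZ_j$.

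**Proposition 5.2.** *There is a constant $C_p$ with the following property. For all $D$ and $\eta>0$ there is $\varepsilon>0$ such that, for all sufficiently large $\Lambda$, all $m$, all $1\le i\le j\le D$ and all $z\in M_m\otimes Z_j$,*
$$Q_{i,\varepsilon}(Tz)\le C_p2^{-(j-i)/2}\|z\|_{X_p}+\eta\|z\|_{S_p[Z_j]}.$$

*Proof.* If the statement fails for a given $C_p$, there is a sequence of counterexamples with $D,\eta,i,j$ fixed, $\varepsilon\to0$, $\Lambda\to\infty$ and $\|z\|_{S_p[Z_j]}=1$. By Hahn–Banach, $Q_{i,\varepsilon}(Tz)=\langle z,Th\rangle$ for some $h$ with $\|h\|_{X_{p'}}\le1$ that has norm at most $\varepsilon$ as a functional on $S_p[Z_i]$. So it suffices to prove
$$\lim|\langle z,Th\rangle|\le C_p2^{-(j-i)/2}\lim\|z\|_{X_p}\tag{10}$$
with a constant depending only on $p$. We reduce this to Proposition 4.2 by a change of density.

Put $r=\min(p,p')$ and $\delta=1/r-1/2$. Fix $t>1$ with $t\delta<1/2$. Polar decomposition gives two factorizations, in which $\rho_1,\rho_2$ are positive matrices of trace one:

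* any $y\in X_r$ equals $\rho_1^\delta y_1$ with $\|y_1\|_2=\|y\|_{X_r}$;
* any $c_0\in M_m$ equals $\rho_2^\delta c_1$ with $\|c_1\|_{2r'}=\|c_0\|_{2r}$.

Given $y$ and $c_0$, take $V\ge\rho_1^{1/t}+\rho_2^{1/t}$ from Lemma 2.2(c), and put $w=V^{t\delta}$. By operator monotonicity, $\rho_n^{2\delta}\le w^2$ for $n=1,2$. Hence
$$\|w^{-1}y\|_2\le\|y\|_{X_r},\qquad\|w^{-1}c_0\|_{2r'}\le\|c_0\|_{2r}.\tag{11}$$
Also $\|w\|_{1/\delta}\le3$. So for all $y'$ and $c$,
$$\|wy'\|_2\le3\|y'\|_{X_{r'}},\qquad\|wc\|_{2r}\le3\|c\|_{2r'}.\tag{12}$$

*Case $p\le2$.* Write $z=c_0ud$ with $\|c_0\|_{2p},\|d\|_{2p}\le1$ and $\|u\|_{M_m(Z_j)}\le2$. Choose $w$ for $y=z$ and this $c_0$. Put $z'=w^{-1}z$ and $h'=wh$.

By (11), $\|z'\|_{p',p;Z_j}\le2$. By (12), every $f$ satisfies
$$|\langle f,h'\rangle|\le\varepsilon\|wf\|_{S_p[Z_i]}\le3\varepsilon\|f\|_{p',p;Z_i}.$$

*Case $p>2$.* Factor $h$ as an element of $S_{p'}[Z_i^*]$. This gives $c_0,d_0$ in the unit ball of $S_{2p'}$ with
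$$|\langle f,h\rangle|\le2\varepsilon\|c_0^*fd_0^*\|_{S_1[Z_i]}\quad\text{for all }f.$$
Choose $w$ for $y=h$ and this $c_0$. Put $z'=wz$ and $h'=w^{-1}h$.

By (12), $\|z'\|_{p',p;Z_j}\le3$. For $f=cud$, (11) gives
$$|\langle f,h'\rangle|\le2\varepsilon\|c_0^*w^{-1}c\|_2\|u\|_{M_m(Z_i)}\|dd_0^*\|_2\le2\varepsilon\|c\|_{2p'}\|u\|_{M_m(Z_i)}\|d\|_{2p}.$$

In both cases $z'$ and $h'$ are bounded in $L_2$, with $\|z'\|_2\|h'\|_2\le3\|z\|_{X_p}$. Lemmas 4.1 and 5.1 show that $z'\in\mathcal S_j$ and $h'\perp\mathcal S_i$. Moreover $\langle z,Th\rangle=\langle z',T_\gamma h'\rangle$ with $|\gamma|=t\delta$. Proposition 4.2 gives (10). ∎

Fix $0<b<1/4$ and put $\kappa=2^{b-1/2}$. Define
$$N_\varepsilon(y)=\Big(\sum_{j=1}^{D+1}\kappa^{jp}Q_{j,\varepsilon}(y)^p\Big)^{1/p}.$$
Then
$$\kappa^{D+1}\|y\|_{X_p}\le N_\varepsilon(y)\le(D+1)\|y\|_{X_p}.\tag{13}$$

**Lemma 5.3.** *For all $D$ and $\varepsilon$ there is $\varepsilon'\in(0,\varepsilon)$ such that, for all sufficiently large $\Lambda$, all $m$ and all $y$,*
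$$N_{\varepsilon'}(Ty)\le C_{p,b}N_\varepsilon(y).$$

*Proof.* Write $Q_j=Q_{j,\varepsilon}(y)$. Let $z_j$ attain the infimum, and put $z_{D+1}=0$ and $y_j=z_j-z_{j+1}$. Then
$$y=(y-z_i)+\sum_{j=i}^Dy_j,\qquad\|y_j\|_{X_p}\le2Q_{j+1},\qquad\|y_j\|_{S_p[Z_j]}\le2Q_{j+1}/\varepsilon .$$
Take $\varepsilon'$ from Proposition 5.2 with $\eta=2^{-D}\varepsilon$. Since $T$ is bounded on $X_p$, we obtain, for $1\le i\le D+1$,
$$\kappa^iQ_{i,\varepsilon'}(Ty)\le C_p'\,\kappa^i\sum_{j=i}^{D+1}2^{-(j-i)/2}Q_j=C_p'\sum_{j=i}^{D+1}2^{-b(j-i)}\kappa^jQ_j .$$
Young's convolution inequality finishes the proof. ∎

Choose $\varepsilon_1>0$ with $2D\varepsilon_1\le\kappa^D2^{-D/2}$, and an integer $L\ge((D+1)\kappa^{-D-1})^p$. Iterate Lemma 5.3 to obtain $\varepsilon_1>\dots>\varepsilon_L$. These numbers do not depend on $\Lambda$.

Let $E_D$ be the operator space structure on $L_2(\Omega)$ with
$$\|y\|_{S_p[E_D]}^p=\frac1L\sum_{n=1}^LN_{\varepsilon_n}(y)^p .$$
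It is the diagonal subspace of a weighted $\ell_p$-sum. To estimate $\|Ty\|_{S_p[E_D]}$, bound the terms with $n\ge2$ by Lemma 5.3. Bound the term $n=1$ by (13) and the choice of $L$. For all sufficiently large $\Lambda$ this gives
$$\sup_m\|T:S_p^m[E_D]\to S_p^m[E_D]\|\le C'_{p,b},\tag{14}$$
with a constant independent of $D$.

## 6. Failure at smaller exponents

Fix $s\in(1,p)$. Let $\widetilde E_D=R_s\cap4^{-D}E_D$ be $L_2(\Omega)$ with the matrix norms
$$\max\{\|y\|_{M_m(R_s)},\ 4^{-D}\|y\|_{M_m(E_D)}\}.$$
The intersection with $R_s$ serves only to make the final example Hilbertian. Let $\beta_q(X)$ denote the UMD constant of a Banach space $X$ in $L_q$.

**Proposition 6.1.** *Let $1<q<p$ and $\Delta=\frac12(\frac1q-\frac1p)$. For every $D$ and all sufficiently large $\Lambda$,*
$$\beta_q(S_q[\widetilde E_D])\ge c\,2^{(\Delta-b)D},$$
*where $c>0$ is absolute.*

*Proof.* Take $m=|\Omega|$ and index the columns by $\Omega$. For a scalar function $f$ on $\Omega$, put $\hat f(\omega)=f(\omega)e_{1\omega}$. By (1), for $1<u,v<\infty$,
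$$\|\hat f\|_{S_v[R_u]}=\nu^{1/r-1/2}\|f\|_{L_r(\mu)},\qquad\frac1r=\frac12+\frac12\Big(\frac1v-\frac1u\Big).\tag{15}$$
Let $x$ be a uniform random leaf, and put $F(x)=\widehat{1_{\Omega_D(x)}}$.

*The norm of $F$.* Take the family equal to $e_{11}$ at $x$ and zero elsewhere, and take $k=F(x)$. This shows that $[F(x)]_{D,p'}\le1$. Since $F(x)$ has only one nonzero row, its left factor can be taken of rank one. Lemma 5.1 therefore gives $\|F(x)\|_{S_p[Z_D]}\le2$. Hence
$$\|F(x)\|_{S_p[E_D]}\le2D\varepsilon_1+\kappa^{D+1}2^{-D/2}\le2\kappa^D2^{-D/2}.$$
Because $s<p$, (15) shows that $\|F(x)\|_{S_p[R_s]}\to0$ as $\Lambda\to\infty$.

Also, $F(x)$ has $\nu2^{-D}$ nonzero columns, so its right factor can be taken of rank at most $\nu2^{-D}$. For large $\Lambda$, Hölder's inequality gives
$$\|F(x)\|_{S_q[\widetilde E_D]}\le(\nu2^{-D})^\Delta\|F(x)\|_{S_p[\widetilde E_D]}\le3\cdot4^{-D}\nu^\Delta\,2^{(b-1-\Delta)D}.\tag{16}$$

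*Stein's inequality.* Let $F_k(x)=1_{\{n_0=k\}}F(x)$. Let $\mathbb E_k$ be conditional expectation given $x|k$, and put $G=\sum_k\mathbb E_kF_k$. Different values of $k$ occupy different columns, so inserting signs in $\sum F_k$ or $\sum\mathbb E_kF_k$ does not change the norm. Bourgain's vector-valued Stein inequality [HNVW, Theorem 4.2.23] gives
$$\|G\|_{L_q(S_q[\widetilde E_D])}\le\beta_q(S_q[\widetilde E_D])\,\|F\|_{L_q(S_q[\widetilde E_D])}.\tag{17}$$
Explicitly, $G(x)=\hat\varphi_x$. Here $\varphi_x(\omega)$ is the probability that $\omega\in\Omega_D(x')$, where $x'$ is uniform among the leaves with $x'|n_0=x|n_0$.

*The norm of $G$.* Let $B=B(x)=\Omega_0(x)\setminus\Omega_1(x)$. A point of $B\cap\Omega_1(x')$ must satisfy $x|n_0=x'|n_0$ and $x|n_1\ne x'|n_1$. By (2), $I_1(1_{B\cap\Omega_1(x')})\le2/\Lambda$ for every leaf $x'$.

By (3) and Lemma 5.1, multiplication by $1_B$ therefore has cb norm at most $(2/\Lambda)^{1/(2p')}$ from $Z_1$ to $R_p$. For large $\Lambda$ this is at most $\varepsilon_L$. Then $\|1_By\|_{X_p}\le2Q_{1,\varepsilon_n}(y)$ for all $n$. So multiplication by $1_B$ has cb norm at most $2/\kappa\le3$ from $E_D$ to $R_p$. By (15) and $\mu(B)\le1$,
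$$\|G(x)\|_{S_q[\widetilde E_D]}\ge\tfrac13\,4^{-D}\nu^\Delta\int_{B(x)}\varphi_x\,d\mu .$$

The average of the last integral over $x$ is
$$\mathbb P\big(\xi(x|n_1)=-1,\ \xi(x'|n_1)=\dots=\xi(x'|n_D)=1\big).$$
With probability at least $1/2$ we have $x|n_1\ne x'|n_1$, and then these $D+1$ nodes are distinct. So the average is at least $2^{-D-2}$. Comparing with (16) in (17) proves the proposition, with $c=1/36$. ∎

## 7. Proof of the theorem

### Part 2

By Proposition 2.1 and interpolation, $I(E)$ is an interval. Let $p\in I(E)$. Choose $1<r_0<p<r_1<\infty$, and let $1/p=(1-\theta)/r_0+\theta/r_1$.

Let $\mathcal U_r$ and $\mathcal L_r$ be the upper and strictly lower triangular subspaces of $S_r^m[E]$. We claim that, uniformly in $m$,
$$\|y\|_{(\mathcal U_{r_0},\mathcal U_{r_1})_\theta}\le C\|y\|_{S_p[E]}\qquad(y\in\mathcal U_p).$$
Take a nearly optimal factorization $y=cud$ with $c,d$ invertible. By triangular factorization we may take $c,d$ upper triangular, absorbing unitaries into $u$. Then $u$ is upper triangular too.

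For this $u$, the bilinear map $(c,d)\mapsto cud$ sends pairs of upper triangular elements of $S_{2r}$ into $\mathcal U_r$, with norm at most $\|u\|_{M_m(E)}$. The scalar triangular subspaces of $S_{2r_0}$ and $S_{2r_1}$ are uniformly complemented by the same projection, so they interpolate. This proves the claim. The same argument applies to $\mathcal L_r$.

Since $T$ is uniformly bounded on $S_p^m[E]$, the addition map
$$(\mathcal U_{r_0},\mathcal U_{r_1})_\vartheta\oplus(\mathcal L_{r_0},\mathcal L_{r_1})_\vartheta\longrightarrow(S_{r_0}^m[E],S_{r_1}^m[E])_\vartheta$$
has a uniformly bounded inverse at $\vartheta=\theta$. By Šneĭberg's theorem [S], an operator between interpolation couples that is invertible at $\theta$ is invertible for nearby $\vartheta$. The neighbourhood and the bounds depend only on $\theta$, the endpoint norms and the norm of the inverse at $\theta$.

Each summand on the left is contractively contained in the space on the right. So $T$ is uniformly bounded on $S_r^m[E]$ for $r$ near $p$, and $I(E)$ is open.

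### Part 1

Put $p=p_1$ and fix $q\in(p_0,p_1)$. Let $\Delta=\frac12(\frac1q-\frac1p)$ and $b=\Delta/2$. For each $D$ choose $\Lambda$ so large that (14) and Proposition 6.1 hold. Call the resulting measure space $\Omega^{(D)}$.

On the Hilbert space $\mathcal H=\bigoplus_{D\ge1}L_2(\Omega^{(D)})$, consider the operator space structures
$$W_0=R_s\cap\Big(\bigoplus_D4^{-D}E_D\Big)_{\ell_p},\qquad W_1=R_s\cap R_p .$$
Both induce the Hilbert norm on $\mathcal H$, by (13) and because $\sum_D4^{-D}(D+1)<1$. By (14) and Proposition 2.1, $p\in I(W_0)$. Also $I(W_1)=(1,\infty)$. Proposition 6.1 gives $q\notin I(W_0)$, which already answers Pisier's question.

To prescribe the endpoint, put $W_\theta=(W_0,W_1)_\theta$. This space is isometric to $\mathcal H$, and $p\in I(W_\theta)$. Define
$$\psi(\theta)=\sup\{1/r:\ r\in I(W_\theta)\}.$$
By interpolation and reiteration, $\psi$ is concave, hence continuous on $(0,1)$. Also $\psi(\theta)\ge(1-\theta)/p+\theta$. So $\psi(\theta)>1/p_0$ for $\theta$ near $1$.

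The summand $L_2(\Omega^{(D)})$ is completely contractively complemented in both $W_0$ and $W_1$. In $W_0$ it is $\widetilde E_D$. By (13), the two structures on it are completely $8^D$-equivalent. So the corresponding summand of $W_\theta$ is completely $8^{\theta D}$-isomorphic to $\widetilde E_D$. Proposition 6.1 gives
$$\beta_q(S_q[W_\theta])\ge c\,2^{(\Delta/2-3\theta)D}\qquad\text{for every }D.$$
For $0<\theta<\Delta/6$ it follows that $q\notin I(W_\theta)$, so $\psi(\theta)\le1/q<1/p_0$.

By continuity, $\psi(\theta)=1/p_0$ for some $\theta\in(0,1)$. By part 2, the space $Y=W_\theta$ satisfies $I(Y)=(p_0,r_1)$ for some $r_1\in(p_1,\infty]$.

Apply the same construction to the pair $p_1'<p_0'$, and let $Y'$ be the operator space dual of the resulting space. Duality replaces each admissible exponent by its conjugate, by Proposition 2.1. So $I(Y')=(r_0,p_1)$ for some $r_0\in[1,p_0)$.

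The space $E=Y\oplus_2Y'$ is isometric to $\ell_2$, and
$$I(E)=I(Y)\cap I(Y')=(p_0,p_1).\qquad∎$$
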